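\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ov}{\overline}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\id}{id}

\title[Singularities of CR Homeomorphisms]{Singularities of CR homeomorphisms between\\ smooth hypersurfaces in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a CR homeomorphism between smooth real hypersurfaces in $\C^2$ is smooth at every point that lies on no analytic disc, without assuming pseudoconvexity or finite type. The same holds in $\C^n$ if the Levi form has at most one zero eigenvalue, and we construct pseudoconvex counterexamples with two zero eigenvalues.
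\end{abstract}

\maketitle

\section{Introduction}

Let $M$ and $M'$ be smooth real hypersurfaces in $\C^n$, $n\ge2$ (smooth means $C^\infty$, and hypersurfaces are embedded but need not be closed). A \emph{CR homeomorphism} is a homeomorphism $f:M\to M'$ such that $f$ and $f^{-1}$ satisfy the tangential Cauchy-Riemann equations in the sense of distributions. The basic example is the boundary value of a biholomorphic map. The \emph{singular set} $\Sigma(f)$ is the closed set of points of $M$ near which $f$ is not a smooth diffeomorphism.

The problem of showing that $\Sigma(f)$ is empty is one of the main reasons for studying the Bergman projection. Fefferman \cite{Fe} proved that biholomorphic maps between smooth bounded strictly pseudoconvex domains extend smoothly. Bell and Ligocka \cite{BL} and Bell \cite{Be81} showed that, for pseudoconvex domains, this follows from regularity of the Bergman projection (condition R). Local theorems for continuous CR maps were obtained by Pinchuk and Tsyganov \cite{PT} for strictly pseudoconvex hypersurfaces, and by Bell \cite{Be88} and Bell and Catlin \cite{BC88} for pseudoconvex hypersurfaces of finite type. Beyond finite type the projection may be irregular. This happens on the worm domains, by work of Barrett \cite{Ba92} and Christ \cite{Ch} in $\C^2$ and of Barrett and \c{S}ahuto\u{g}lu \cite{BS} in $\C^n$.

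For real-analytic hypersurfaces much less has to be assumed. If $M$ and $M'$ contain no analytic discs then every continuous CR map between them is real-analytic, by theorems of Huang \cite{Hu} for $n=2$ and of Diederich and Pinchuk \cite{DP} for all $n$. (An \emph{analytic disc} is a nonconstant holomorphic image of the unit disc. See Kossovskiy and Lamel \cite{KL} for what can happen when discs are present.) A smooth hypersurface without discs can be of infinite type on a large set, and its Levi form can change sign there. In this paper we determine when the absence of discs still forces regularity. The answer depends on the number of zero eigenvalues of the Levi form.

\begin{theorem}\label{Regular}
Let $f:M\to M'$ be a CR homeomorphism between smooth hypersurfaces in $\C^n$ and let $p\in M$. Suppose that the Levi form of $M$ has at most one zero eigenvalue at $p$ and that no analytic disc in $M$ passes through $p$. Then $f$ is a smooth diffeomorphism near $p$.
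\end{theorem}

In dimension two the condition on the Levi form is vacuous.

\begin{corollary}\label{DimTwo}
A CR homeomorphism between smooth hypersurfaces in $\C^2$ is a smooth diffeomorphism near every point that lies on no analytic disc in the hypersurface.
\end{corollary}

Theorem \ref{Regular} fails as soon as two zero eigenvalues are allowed.

\begin{theorem}\label{Irregular}
Let $n\ge3$ and $k\geq0$ be integers. There exist smooth pseudoconvex hypersurfaces $M,M'\subset\C^n$ that contain no analytic discs and are strictly pseudoconvex on dense open sets, and a CR homeomorphism $f:M\to M'$, such that $f$ and $f^{-1}$ are of class $C^k$ but $f$ is not of class $C^{k+\ep}$ for any $\ep>0$. The Levi form of $M$ has at most two zero eigenvalues at each point.
\end{theorem}

Theorem \ref{Regular} comes from a statement on propagation of singularities in which the Levi form plays no role. A locally closed set $E\subset\C^n$ is a \emph{local maximum set} if no smooth strictly plurisubharmonic function defined near a point of $E$ has a local maximum on $E$ at that point (compare \cite{Sl}). The hypersurface $M$ is \emph{minimal} at $p$ if it contains no germ of a complex hypersurface through $p$.

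\begin{theorem}\label{Maximum}
Let $f:M\to M'$ be a CR homeomorphism between smooth hypersurfaces in $\C^n$. If $M$ is minimal at $p$, then the intersection of $\Sigma(f)$ with some neighborhood of $p$ is a local maximum set.
\end{theorem}

Testing with $|z|^2$, and with the square of the distance to a totally real submanifold, gives the following.

\begin{corollary}\label{Removable}
Suppose that $M$ is minimal at every point. If $\Sigma(f)$ is compact, or lies in a smooth totally real submanifold, then it is empty.
\end{corollary}

\begin{remark}
The hypothesis on discs cannot be dropped from Theorem \ref{Regular}. Near its annulus, the boundary of the limit domain in \cite{BS} is locally equivalent to $\re z_1=|z_2|^2+\dots+|z_{n-1}|^2$, and $z_n\mapsto z_n+\sqrt{z_1}$ is a singular CR homeomorphism of this hypersurface. On the boundaries of the smooth worm domains of \cite{BS}, however, every CR homeomorphism defined near the closed annulus is smooth. Indeed, its singular set lies in the annulus by Theorem \ref{Regular}, so Corollary \ref{Removable} applies. The hypothesis of one zero eigenvalue also appears, in connection with compactness of the $\ov\partial$-Neumann operator, in \cite{SS}.
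\end{remark}

\begin{remark}
Continuity of $f$ is assumed throughout. We do not settle whether a biholomorphic map between arbitrary smooth bounded domains must extend continuously.
\end{remark}

For Theorem \ref{Maximum} we extend $f$ to a biholomorphic map $F$ on one side of $M$. As in \cite{Be81}, the functions $F^\beta\det F'$ are almost orthogonal to holomorphic functions concentrated near the boundary. If the normal direction can be approximated by a holomorphic vector field, such orthogonality leads to smoothness; this idea is due to Barrett \cite{Ba86}. In general that is possible only on small patches, and the cutoff functions create errors of top order. We absorb these errors by assembling all the functions $F^\beta\det F'$ into one Hilbert space valued function with a large parameter, whose role is similar to that of Kohn's weight \cite{Ko}.

Section \ref{Geometry} contains the extension and a comparison of boundary distances, and section \ref{Estimates} contains the estimates. Theorems \ref{Maximum} and \ref{Regular} are proved in section \ref{ProveRegular}. Section \ref{ProveIrregular}, which is independent of the others, gives the proof of Theorem \ref{Irregular}.

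\section{Geometry of the Extension}\label{Geometry}

We say that $F:D\to D'$ is a \emph{one-sided extension} of $f:M\to M'$ if
\begin{itemize}
\item[i.] $D,D'$ are bounded domains, $F$ is biholomorphic, and $F$ extends to a homeomorphism $\ov D\to\ov{D'}$;
\item[ii.] $M\subset bD$ and $M'\subset bD'$ are relatively open, and near each of their points the corresponding domain has a smooth defining function;
\item[iii.] $F=f$ on $M$.
\end{itemize}
We then write $G=F^{-1}$ and $J=\det F'$, and we let $\delta,\delta'$ be the distances to $bD,bD'$.

We use three facts about continuous CR functions on a smooth hypersurface (see \cite{BER}).
\begin{itemize}
\item Near any point they are uniform limits of holomorphic polynomials \cite{BT}.
\item If $M$ is minimal at $p$ and $U$ is a neighborhood of $p$ in $M$, then all continuous CR functions on $U$ extend holomorphically to a common one-sided neighborhood of $p$ \cite{Tr}.
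\item If the Levi form at $p$ has eigenvalues of both signs, they extend to a common full neighborhood of $p$ (Lewy).
\end{itemize}

\begin{proposition}\label{Extension}
Let $f:M\to M'$ be a CR homeomorphism. If $M$ is minimal at $p$, then the restriction of $f$ to some neighborhood of $p$ has a one-sided extension. If the Levi form at $p$ has eigenvalues of both signs, then $p\notin\Sigma(f)$.
\end{proposition}

\begin{proof}
Choose a compact neighborhood $K$ of $p$ in $M$ such that $f$ and $f^{-1}$ are uniform limits of polynomial maps on $K$ and $K'=f(K)$. These maps converge on the polynomial hulls to maps $F:\widehat K\to\widehat{K'}$ and $G:\widehat{K'}\to\widehat K$. The map $G\circ F-\id$ is a uniform limit of polynomial maps on $\widehat K$ and vanishes on $K$, so it vanishes on $\widehat K$. Thus $F$ is injective on $\widehat K$ and biholomorphic on its interior.

Let $D$ be a connected one-sided (or full) neighborhood of $p$ to which all continuous CR functions on the relative interior of $K$ extend. Then $D\subset\widehat K$. For if $z\in D$ and $|P(z)|>\max_K|P|$ for a polynomial $P$, then $1/(P-P(z))$ does not extend to $D$. This proves the second assertion.

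For the first, take a ball $B'$ about $f(p)$ that is divided into two sides by $M'$ and satisfies $B'\cap M'\subset K'$. Shrink $D$ so that $D\cap K=\emptyset$ and $F(\ov D)\subset B'$. By injectivity, $D'=F(D)$ misses $M'$, so it lies on one side. Invariance of domain, applied to the doubles of the two manifolds with boundary, shows that $D'$ fills out this side near $f(p)$.
\end{proof}

For pseudoconvex domains the next proposition follows from the Hopf lemma. Here we replace the distance to the boundary by a radius of convergence of $F$. The translation argument is adapted from the construction of bounded plurisubharmonic exhaustions in \cite{KR,Ha}.

\begin{proposition}\label{Distance}
Let $F$ be a one-sided extension and $p\in M$. There are constants $A,C$ such that
\[\delta'(F(z))^A\le C\delta(z)\quad\text{and}\quad\delta(z)^A\le C|J(z)|\]
for all $z\in D$ near $p$.
\end{proposition}

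\begin{proof}
We may assume that $|F|\le1$. Put
\[\Lambda(z)=\max\Big\{1,\ \sup_{j\ge1,\ |\xi|=1}\big|\partial_\xi^jF(z)/j!\big|^{1/j}\Big\},\]
where $\partial_\xi$ is the complex derivative in the direction $\xi$. Then $\Lambda\le\max\{1,1/\delta\}$. On the ball of radius $1/(2\Lambda(z))$ about $z$, the Taylor series of $F$ converges and differs from $F(z)$ by at most $1$. The Cauchy estimates therefore give
\begin{equation}\label{Slow}
\Lambda(\widetilde z)\le4\Lambda(z)\quad\text{if }[z,\widetilde z]\subset D\text{ and }|\widetilde z-z|\le1/(4\Lambda(z)).
\end{equation}
In particular the upper semicontinuous regularization satisfies $\Lambda^*\le4\Lambda$. The function $\log\Lambda^*$ is plurisubharmonic.

Let $\nu$ be the inner unit normal at $p$. There are a neighborhood $U$ of $p$ and $s_0\in(0,1)$ such that $z+s\nu\in D$ and $\delta(z+s\nu)\ge s/2$ for $z\in U\cap D$ and $0<s<s_0$. Hence $s\Lambda(z+s\nu)\le2$. Using \eqref{Slow} from both ends of the segment we get
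\[\tfrac14\min\{1,s\Lambda(z)\}\le s\Lambda(z+s\nu)\le8\min\{1,s\Lambda(z)\}.\]
So $\psi_s(z)=\log(s\Lambda^*(z+s\nu)/32)$ is plurisubharmonic on $U\cap D$, and
\[-\log128\le\psi_s-\min\{0,\log s\Lambda\}\le0.\]

Fix a small $r>0$. For $w\in D'$ near $F(p)$, let $w_0$ be the nearest boundary point and $\nu'$ the inner unit normal there. The disc $\gamma(\zeta)=G(w_0+r(1-\zeta)\nu')$, $|\zeta|<1$, lies in $U\cap D$. Let $r_j=\exp(-2^{-j})$ and $m_j=\sup_{|\zeta|\le r_j}\log\Lambda(\gamma(\zeta))$. The number $m_0$ is bounded independently of $w$.

Suppose that $s=e^{-m_{j+1}}<s_0$. The subharmonic function $\psi_s\circ\gamma$ is nonpositive, and is at most $m_j-m_{j+1}$ for $|\zeta|\le r_j$. By the three circles theorem,
\[-\log128\le\sup_{|\zeta|\le r_{j+1}}\psi_s\circ\gamma\le(m_j-m_{j+1})/2.\]
In all cases, then, $m_{j+1}\le\max\{m_j+2\log128,\log(1/s_0)\}$, so $m_j\le C(j+1)$. Since $G(w)=\gamma(1-\delta'(w)/r)$, there is $a>0$ such that
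\[|F'(z)|\le C\delta'(F(z))^{-a}\quad\text{near }p.\]
Thus $(\delta'\circ F)^{a+1}$ has bounded gradient near $p$. It vanishes on $M$, and the first inequality follows. Interchanging $F$ and $G$ gives $|G'(F(z))|\le C\delta(z)^{-a'}$, which implies the second.
\end{proof}

\section{Weighted Estimates}\label{Estimates}

Throughout this section $F:D\to D'$ is a one-sided extension, $P$ is a holomorphic polynomial, and
\[\Psi(w)=2\re P(w)+|w|^2,\qquad\mu=\max_{\ov{D'}}\Psi.\]
Our goal is the following proposition.

\begin{proposition}\label{TwoConstants}
Let $U_1\Subset U_2$ be balls centered at $p\in M$ with $\ov U_2\cap bD\subset M$. Suppose that $\Psi(F(p))>0$ and that $\Psi\circ F<0$ on $\Sigma(f)\cap(\ov U_2\setminus U_1)$. Then $F$ is smooth up to the boundary near $p$.
\end{proposition}

The proof is given at the end of the section. Let $\Hil=L^2(\C^n)$, with variable $\xi$, norm $|\cdot|$ and inner product $\langle\cdot,\cdot\rangle$. The symbols $\partial_j$ and $\partial^\alpha$ denote derivatives with respect to the holomorphic variables only.

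\begin{lemma}\label{Parts}
Let $x$ be a smooth real function on an open set $U$ with $\partial_1x\ne0$, and put $L\phi=\partial_1(\phi/\partial_1x)$. Let $\phi$ and $h$ be $\Hil$-valued functions on $U^+=\{x>0\}$, with $h$ holomorphic and square integrable, and $\phi$ smooth and zero outside a compact subset of $U$. If $x^j\partial_1^j\phi\in L^2$ for $0\le j\le k$, then
\[\int_{U^+}\langle\phi,h\rangle\,dV=\frac{(-1)^k}{k!}\int_{U^+}x^k\langle L^k\phi,h\rangle\,dV.\]
\end{lemma}

\begin{proof}
For $\psi=L^{j-1}\phi$ we have $\partial_1\langle x^j\psi/\partial_1x,h\rangle=\langle jx^{j-1}\psi+x^jL\psi,h\rangle$. The integral of the left side is zero. To see this, insert a cutoff function of $x/\ep$; the resulting error is at most $C\int_{0<x<\ep}x^{j-1}|\psi||h|\,dV$, which tends to zero. Now take $j=1,\dots,k$.
\end{proof}

The next lemma is a local form of Bell's lemma \cite{Be81}.

\begin{lemma}\label{Bell}
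Let $V$ be a sufficiently small ball about a point of $M'$. For every $N$ there are $m$ and $C$ such that
\[\Big|\int_D\langle J\,\phi\circ F,h\rangle\,dV\Big|\le C\|\phi\|_{C^m(\ov{D'})}\sup\delta^N|h|\]
for all $\phi\in C_0^\infty(V,\Hil)$ and all bounded holomorphic $h:G(V\cap D')\to\Hil$.
\end{lemma}

\begin{proof}
The integral equals $\int_{D'}\langle\phi,(h\circ G)\det G'\rangle\,dV$, and $\det G'\in L^2(D')$. After a rotation, apply Lemma \ref{Parts} with a defining function of $D'$ and with $k=m\ge AN$. Then use Proposition \ref{Distance}.
\end{proof}

For $t\ge1$ define holomorphic maps $e:\C^n\to\Hil$ and $u:D\to\Hil$ by
\[e(w)(\xi)=\exp\big(t\,w\cdot\ov\xi-t|\xi|^2/2\big),\qquad u=J\,\exp(tP\circ F)\,e\circ F.\]
The vectors $e(w)$ are the usual coherent states, and $|e(w)(\xi)|^2=e^{t|w|^2-t|\xi-w|^2}$. Fix an integer $k\ge2$ and put
\[S=\sum_{|\alpha|\le k}|\partial^\alpha u|.\]
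From now on, constants $C$ may depend on $k$ and on cutoff functions, but not on $t$ or on the parameter $\sigma$ introduced below. A change of variables gives $\int_D|u|^2\,dV\le Ce^{\mu t}$, so by the Cauchy estimates
\begin{equation}\label{Cauchy}
\delta^{|\alpha|}\partial^\alpha u\in L^2(D)\quad\text{and}\quad S\le C\delta^{-n-k}e^{\mu t/2}.
\end{equation}

For $\chi\in C_0^\infty(\C^n)$ let $T_\chi$ be multiplication by $\chi(\xi)$ on $\Hil$. The next lemma allows us to replace the rough function $\chi(F)$ by the constant operator $T_\chi$, with no bound on the derivatives of $F$.

\begin{lemma}\label{Coherent}
For $|\alpha|\le k$ we have, at every point of $D$,
\begin{gather}
|\partial^\alpha(\chi(F)u)-T_\chi\partial^\alpha u|+|\chi(F)\partial^\alpha u-T_\chi\partial^\alpha u|\le Ct^{-1/2}|\partial^\alpha u|,\label{Commute}\\
|\partial^\alpha(\chi(F)J)|\le Ct^Ce^{-t\Psi(F)/2}|\partial^\alpha u|.\label{Extract}
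\end{gather}
\end{lemma}

\begin{proof}
Fix $z\in D$ and let $w=F(z)$. Since $F$ is holomorphic, there is a polynomial $\Pi$ of degree at most $k$ such that
\[\partial^\alpha\big(J\exp(tP\circ F)\,\psi\circ F\big)(z)=\Pi(\partial_w)\psi(w)\]
for all smooth $\psi$. Thus $\partial^\alpha u(z)=\Pi(t\ov\xi)e(w)$, and by the Leibniz rule
\[\partial^\alpha(\chi(F)u)(z)=\sum_\beta\frac{\partial^\beta\chi(w)}{\beta!}\,\Pi^{(\beta)}(t\ov\xi)\,e(w).\]
Substitute $\xi=w+\ov Y/\sqrt t$ and put $q(Y)=\Pi(t\ov w+\sqrt t\,Y)$. Then $\Pi^{(\beta)}(t\ov\xi)=t^{-|\beta|/2}q^{(\beta)}(Y)$ and $|\chi(\xi)-\chi(w)|\le Ct^{-1/2}|Y|$. Moreover,
\[|\partial^\alpha u(z)|^2=t^{-n}e^{t|w|^2}\|q\|_*^2,\qquad\|q\|_*^2=\int_{\C^n}|q|^2e^{-|Y|^2}dV(Y).\]
The polynomials of degree at most $k$ form a finite-dimensional space, so $\|q^{(\beta)}\|_*+\||Y|q\|_*\le C\|q\|_*$. This proves \eqref{Commute}.

The coefficients of $\Pi$ are at most $Ct^{k/2}\|q\|_*$. Taking $\psi=\chi\exp(-tP)$ gives \eqref{Extract}.
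\end{proof}

For $0<\sigma<1$ put
\[\omega(x)=\Big(\frac{x}{x+\sigma}\Big)^{k-1},\qquad\|g\|_U^2=\int_{U\cap D}\delta^{k+1}\omega(\delta)|g|^2\,dV.\]
Since $\omega(x)\le\sigma^{1-k}x^{k-1}$, the norm $\|S\|_D$ is finite by \eqref{Cauchy}. The function $\omega$ is increasing, and
\begin{equation}\label{Doubling}
\omega(rx)\ge r^{k-1}\omega(x)\quad\text{for }0<r<1.
\end{equation}
For functions on an interval $(0,a]$ we write $[g]^2=\int_0^ax^{k+1}\omega(x)|g(x)|^2dx$.

\begin{lemma}\label{Hardy}
For $j\geq0$ we have
\begin{gather}
\iint_{0<x<y<a}x^k\omega(y)|g_1(x)||g_2(y)|\,dx\,dy\le2[g_1][g_2],\label{HardyOne}\\
[x^jg]\le2[x^{j+1}g']+C|g(a)|.\label{HardyTwo}
\end{gather}
\end{lemma}

\begin{proof}
By Hardy's inequality, the kernel $1/y$ on $\{0<x<y\}$ defines an operator of norm $2$ on $L^2(0,\infty)$. Both $\omega(x)$ and $x^{k-1}/\omega(x)$ are increasing. The second fact gives
\[x^k\omega(y)\le y^{-1}\big(x^{k+1}\omega(x)\big)^{1/2}\big(y^{k+1}\omega(y)\big)^{1/2}\quad\text{for }x<y,\]
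and hence \eqref{HardyOne}. The first fact and $|g(x)|\le|g(a)|+\int_x^a|yg'(y)|\,dy/y$ give \eqref{HardyTwo}.
\end{proof}

\begin{proposition}\label{Basic}
For every $p\in M$ and every neighborhood $U$ of $p$, there are a neighborhood $U_0$ of $p$ and a constant $C$ such that
\begin{equation}\label{BasicEstimate}
\|S\|_{U_0}^2\le Ct^{-1/2}\|S\|_U^2+Ct^Ce^{\mu t}
\end{equation}
for all $t\ge C$ and $0<\sigma<1$.
\end{proposition}

\begin{proof}
Call a quantity \emph{negligible} if it has a bound of the form on the right side of \eqref{BasicEstimate}. Let
\[c=\int_0^1r^{k-1}(1-r)^k\,dr,\qquad\theta=\frac{c}{2k+2}.\]
After a translation and a unitary change of coordinates, $p=0$ and $D$ is given near $p$ by $x>0$, where
\[x=\re z_1-\varphi(v),\qquad v=(\im z_1,z_2,\dots,z_n),\qquad\varphi(0)=0,\quad d\varphi(0)=0.\]
Then $dV=dx\,dv$, and $2\partial_1x=1+i\vartheta$ with $\vartheta=\partial\varphi/\partial\im z_1$. On holomorphic functions $\partial/\partial x$ agrees with $\partial_1$. Put $R_j=\{|v|<j\ell,\ 0<x<j\ell\}$. Choose $\ell$ so small that $R_9\subset U\cap D$, and that $|d\varphi|\le\theta$ and $x/2\le\delta\le x$ on $R_9$. By \eqref{Doubling}, replacing $\delta$ by $x$ changes our norms on $R_9$ only by bounded factors.

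We first dispose of the lower order terms $S'=xS+\sum_{|\alpha|<k}|\partial^\alpha u|$. Use \eqref{HardyTwo}, and then use \eqref{Cauchy} on the set where $x\ge t^{-1/2}$. This gives
\[\|S'\|_{R_9}\le C\|xS\|_{R_9}+Ce^{\mu t/2}\le Ct^{-1/2}\|S\|_U+Ct^Ce^{\mu t/2}.\]
Hence $\|S'\|_{R_9}^2$ and $\|S'\|_{R_9}\|S\|_U$ are negligible.

Since $G$ is continuous, there is a ball $V$ about $F(p)$ as in Lemma \ref{Bell} with $G(V\cap D')\subset R_1$. Choose $\chi\in C_0^\infty(V)$ with $0\le\chi\le1$ and $\chi=1$ near $F(p)$, and choose $U_0$ so that $\chi(F)=1$ on $U_0\cap D$. Let $\eta(v)$ be smooth, with $0\le\eta\le1$, supported in $|v|<3\ell$ and equal to $1$ for $|v|\le2\ell$. Put
\[g=T_\chi\partial_1^ku,\qquad\Gamma^2=\int_{R_9}\eta\,x^{k+1}\omega(x)|g|^2\,dV<\infty.\]
The main step is to show that $\Gamma^2$ is negligible.

A subscript $s$ will denote translation, as in $g_s(z)=g(z_1+s,z_2,\dots,z_n)$. For $0<\ep<3\ell$, apply Lemma \ref{Bell} with $\phi=\chi^2\exp(tP)e$ and $h=(\partial_1^ku)_{2\ep}$. By \eqref{Cauchy},
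\[\Big|\int_D\langle\chi^2(F)u,h\rangle\,dV\Big|\le Ct^Ce^{\mu t}\]
uniformly in $\ep$. Lemma \ref{Parts} applies to this integral, by \eqref{Cauchy} and \eqref{Commute}. We then insert the factor $\eta$, which equals $1$ on the support of $\chi(F)$, and use \eqref{Commute} for $\chi^2$. The result is
\begin{equation}\label{Pairing}
\Big|\int_{R_3}\frac{\eta\,x^k}{(1+i\vartheta)^k}\langle g,g_{2\ep}\rangle\,dV\Big|\le Ct^Ce^{\mu t}+C\int_{R_3}x^k\big(t^{-1/2}S+S'\big)S_{2\ep}\,dV.
\end{equation}
For $0\le s\le\ep$ let
\[Q(\ep,s)=\int_{R_3}\eta\,x^k\langle g_s,g_{2\ep-s}\rangle\,dV.\]
Multiply \eqref{Pairing} by $\omega(\ep)$ and integrate in $\ep$. We use \eqref{HardyOne} with $y=x+2\ep$, together with $\omega(\ep)\le\omega(y)$ and $|(1+i\vartheta)^{-k}-1|\le k\theta$. This gives
\begin{equation}\label{StepOne}
\int_0^{3\ell}\omega(\ep)|Q(\ep,0)|\,d\ep\le k\theta\Gamma^2+\text{negligible}.
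\end{equation}

Next we move $s$ from $0$ to $\ep$. The function $Q$ is continuous at $s=0$, because $x^k|g_s|\le|x^kg|_s$ and $x^kg$ is integrable. Since $g$ is holomorphic,
\[\frac{\partial}{\partial s}\langle g_s,g_{2\ep-s}\rangle=-i\frac{\partial}{\partial\im z_1}\langle g_s,g_{2\ep-s}\rangle.\]
Integrate by parts. The only boundary term comes from $x=3\ell$, and it is $O(e^{\mu t})$. Therefore
\[|Q(\ep,\ep)-Q(\ep,0)|\le Ce^{\mu t}+\int_0^\ep\!\!\int_{R_3}kx^{k-1}(\theta\eta+Cx)|g_s||g_{2\ep-s}|\,dV\,ds.\]
Again multiply by $\omega(\ep)$ and integrate. Replace $(s,\ep)$ by $x'=x+s$ and $y=x+2\ep-s$. Then $ds\,d\ep=\frac12dx'dy$, $x<x'<y$ and $\ep\le y$. Since $\int_0^{x'}kx^{k-1}dx=(x')^k$, inequality \eqref{HardyOne} gives
\begin{equation}\label{StepTwo}
\int_0^{3\ell}\omega(\ep)|Q(\ep,\ep)-Q(\ep,0)|\,d\ep\le\theta\Gamma^2+\text{negligible}.
\end{equation}

Finally, \eqref{Doubling} shows that $\int_0^y\omega(\ep)(y-\ep)^kd\ep\ge c\,y^{k+1}\omega(y)$. Hence
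\begin{equation}\label{StepThree}
\int_0^{3\ell}\omega(\ep)Q(\ep,\ep)\,d\ep\ge c\int_{R_3}\eta\,x^{k+1}\omega(x)|g|^2\,dV\ge c\,\Gamma^2-Ce^{\mu t}.
\end{equation}
As $(k+1)\theta=c/2$, the inequalities \eqref{StepOne}--\eqref{StepThree} show that $\Gamma^2$ is negligible.

Now let $|\alpha|=k$. For large $t$, \eqref{Commute} gives $|\partial^\alpha u|\le2|T_\chi\partial^\alpha u|$ on $U_0\cap D\subset R_1$. Apply \eqref{HardyTwo} $k$ times, and then apply the Cauchy estimates on the balls $B(z,\delta(z)/4)\subset R_2$, $z\in R_1$:
\[\|T_\chi\partial^\alpha u\|_{R_1}\le C\|x^k\partial^\alpha g\|_{R_1}+Ce^{\mu t/2}\le C\Gamma+Ce^{\mu t/2}.\]
Together with the bound for $S'$, this proves \eqref{BasicEstimate}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{TwoConstants}]
Cover $M\cap\ov U_1$ by finitely many of the sets $U_0$ from Proposition \ref{Basic}, with $U=U_2$, and use \eqref{Cauchy} on the rest of $U_1\cap D$. Since $\|S\|_{U_1}$ is finite, it can be absorbed when $t$ is large, and
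\[\|S\|_{U_1}^2\le\|S\|_{U_2\setminus U_1}^2+Ct^Ce^{\mu t}.\]

By boundary regularity for harmonic functions, $F$ is smooth up to $M\setminus\Sigma(f)$. The compact subset of $\ov D\cap(\ov U_2\setminus U_1)$ on which $\Psi\circ F\ge0$ misses $\Sigma(f)$, so $S\le Ct^ke^{\mu t/2}$ there. Where $\Psi\circ F<0$, the chain rule and the Cauchy estimates for the bounded map $F$ give
\[\delta^kS\le Ct^k\sum_{|\alpha|\le k}\delta^{|\alpha|}|\partial^\alpha J|.\]
The last sum is in $L^2(D)$, because $J$ is. Consequently
\begin{equation}\label{Balance}
\|S\|_{U_1}^2\le Ct^C\big(\sigma^{1-k}+e^{\mu t}\big).
\end{equation}

Note that $\mu>0$. Choose $\kappa>0$ and a neighborhood $U_3\Subset U_1$ of $p$ such that $\Psi\circ F\ge2\kappa\mu$ on $U_3\cap D$. Neither depends on $k$. For $z\in U_3\cap D$ close to $M$, take
\[\sigma=\delta(z),\qquad t=\frac{k-1}{\mu}\log\frac1{\delta(z)}.\]
The mean value inequality on $B(z,\delta(z)/2)$ and \eqref{Balance} give $S(z)\le Ct^C\delta(z)^{-n-k}$. Apply \eqref{Extract} with $\chi(w)=w^\beta$ near $\ov{D'}$. We obtain
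\[|\partial^\alpha(F^\beta J)|\le C\delta^{\kappa(k-1)-n-k-1}\quad\text{on }U_3\cap D,\qquad|\alpha|\le k.\]
Integration along the normals shows that the derivatives of $F^\beta J$ of order at most $\kappa(k-1)-n-3$ are bounded in a neighborhood of $p$ that does not depend on $k$. Since $k$ is arbitrary, all derivatives of all the functions $F^\beta J$ are bounded there.

It remains to divide by $J$. This is an easy case of the division theorem of \cite{BC82,DF}, and we give a direct argument. We claim that every derivative of $F$ is $O(\delta^{-\ep})$ near $p$ for every $\ep>0$. Suppose that this holds for derivatives of order less than $m$. Let $|\xi|=1$, and let $T(\zeta)$ be the Taylor polynomial of degree $m-1$ of $\zeta\mapsto F_i(z+\zeta\xi)$. The coefficient of $\zeta^{mN}$ in
\[\big(F_i(z+\zeta\xi)-T(\zeta)\big)^NJ(z+\zeta\xi)\]
is $(\partial_\xi^mF_i(z)/m!)^NJ(z)$. By the binomial theorem and the induction hypothesis, this coefficient is $O(\delta(z)^{-1})$. Proposition \ref{Distance} then gives $\partial_\xi^mF_i=O(\delta^{-(A+1)/N})$ for every $N$, which proves the claim. One more integration shows that all derivatives of $F$ are bounded near $p$.
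\end{proof}

\section{Proof of Theorems \ref{Maximum} and \ref{Regular}}\label{ProveRegular}

\begin{proof}[Proof of Theorem \ref{Maximum}]
By Proposition \ref{Extension} we may shrink $M$ so that $f$ has a one-sided extension $F$. Suppose that a strictly plurisubharmonic function has a local maximum on $\Sigma=\Sigma(f)$ at $a\in\Sigma$. Its Levi polynomial $P_0$ at $a$ satisfies $P_0(a)=0$ and $\re P_0(z)\le-c|z-a|^2$ on $\Sigma$ near $a$, for some $c>0$.

Take small balls $U_1\Subset U_2$ about $a$, and $b>0$ such that $\re P_0\le-4b$ on $\Sigma\cap(\ov U_2\setminus U_1)$. Since $P_0\circ f^{-1}$ is a CR function, there is a polynomial $P_1$ with $|P_1\circ f-P_0|\le b$ on $M\cap\ov U_2$. For large $N$ the polynomial $P=N(P_1+2b)$ satisfies the hypotheses of Proposition \ref{TwoConstants}. Hence $f$ is smooth near $a$.

Proposition \ref{TwoConstants} also applies to $G$, with small balls about $f(a)$ and $P=N(P_0+b')$, where $b'>0$ is small and $N$ is large. Hence $f^{-1}$ is smooth near $f(a)$. This contradicts $a\in\Sigma$.
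\end{proof}

If no analytic disc in $M$ passes through $p$, then $M$ is minimal at $p$. So Theorem \ref{Regular} follows from the next proposition, which shows that singularities propagate along complex curves.

\begin{proposition}\label{Curves}
Suppose that $M$ is minimal at $p\in\Sigma(f)$ and that the Levi form has at most one zero eigenvalue at $p$. Then $\Sigma(f)$ contains a complex curve through $p$.
\end{proposition}

We need two classical results. Bony's theorem \cite{Bo} says that a closed set $E$ is invariant under the local flow of a smooth real vector field $X$, provided that $X\gamma(a)=0$ whenever a smooth function $\gamma$ has a local maximum on $E$ at $a$. Sussmann's theorem \cite{Su} says that the orbits of a family of smooth vector fields are immersed submanifolds to which the fields are tangent. The bracket computation below is similar to the one for the Levi foliation in \cite{Fr}.

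\begin{proof}
We work in a small ball about $p$ in which $\Sigma=\Sigma(f)$ is a closed local maximum set. Let $\rho$ be a defining function for $M$ and let $H_\gamma$ denote the complex Hessian of a function $\gamma$.

The Levi form is not definite at any point of $\Sigma$, since near such a point $M$ would have a strictly plurisubharmonic defining function. By Proposition \ref{Extension}, it does not have eigenvalues of both signs. After a possible change of sign of $\rho$, it is therefore positive semidefinite of rank $n-2$ on $\Sigma$.

Choose a smooth frame $L,L_2,\dots,L_{n-1}$ for the $(1,0)$ vector fields annihilating $\rho$, such that $H_\rho$ is positive definite on the span of the $L_j$. Subtracting a combination of the $L_j$ from $L$, we may assume that $H_\rho(L,\ov L_j)\equiv0$. Then $L$ spans the kernel of the Levi form at each point of $\Sigma$.

We claim that if a real function $\gamma$ has a local maximum on $\Sigma$ at $a$, then
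\begin{equation}\label{Touch}
H_\gamma(L,\ov L)(a)\le0\quad\text{and}\quad L\gamma(a)=0.
\end{equation}
If the first statement failed, then $\gamma+A\rho+B\rho^2$ would be strictly plurisubharmonic near $a$ for $1\ll A\ll B$, which is impossible. The second statement follows by applying the first to $\gamma+A(\gamma-\gamma(a))^2$ and letting $A\to\infty$. By Bony's theorem, $\Sigma$ is invariant under the flows of $\re L$ and $\im L$.

Let $\I$ be the ideal of smooth functions that vanish on $\Sigma$, and let $\nabla$ denote differentiation of the coefficients of a vector field. By \eqref{Touch}, applied to $\pm\gamma$, the fields $L$ and $\ov L$ preserve $\I$, and $H_\gamma(L,\ov L)\in\I$ for $\gamma\in\I$. Put $Y=\nabla_{\ov L}L$. Since
\[Y\gamma=\ov LL\gamma-H_\gamma(L,\ov L),\]
the field $Y$ also preserves $\I$. In particular $Y\rho\in\I$. So on $\Sigma$ we have $Y=bL+Z$, where $b$ is a smooth function and $Z$ is a smooth combination of the $L_j$. The fields $Z$ and $\ov Z$ preserve $\I$, and $H_\rho(L,\ov Z)\equiv0$.

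By the symmetry of the third derivatives of $\rho$,
\[\ov L\big(H_\rho(L,\ov Z)\big)-\ov Z\big(H_\rho(L,\ov L)\big)=H_\rho(Y,\ov Z)-H_\rho(\nabla_{\ov Z}L,\ov L)+H_\rho\big(L,\ov{[L,Z]}\big).\]
The left side vanishes on $\Sigma$. So do the last two terms, because $[L,Z]\rho=0$ and $(\nabla_{\ov Z}L)\rho=-H_\rho(L,\ov Z)=0$. Hence $H_\rho(Z,\ov Z)=H_\rho(Y,\ov Z)=0$ on $\Sigma$, and $Z=0$ there. It follows that
\[[\ov L,L]=Y-\ov Y=bL-\ov b\,\ov L\quad\text{on }\Sigma.\]
The orbit of $p$ under $\re L$ and $\im L$ is an immersed submanifold contained in $\Sigma$, and on it these two fields span an involutive distribution. The integral surface through $p$ has complex tangent planes, so it is a complex curve.
\end{proof}

\section{Proof of Theorem \ref{Irregular}}\label{ProveIrregular}

By Theorem \ref{Maximum}, the singularities have to lie on a local maximum set without analytic discs. Such sets were found by Wermer \cite{We}. The next lemma is a version of his construction, in the recursive form used in \cite{Du}. Let $B_r$ be the ball of radius $r$ about the origin in $\C^2$, with coordinates $\zeta=(\zeta_1,\zeta_2)$.

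\begin{lemma}\label{Wermer}
There are polynomials $P_1,P_2,\dots$ on $\C^2$ with the following properties.
\begin{itemize}
\item[i.] If $\zeta\in\ov B_3$ and $|P_{j+1}(\zeta)|\le2$, then $|P_j(\zeta)|\le1$.
\item[ii.] The set $K=\{\zeta\in\ov B_3:|P_j(\zeta)|\le1\text{ for all }j\}$ contains a point $a\in B_{1/2}$ and contains no analytic disc.
\item[iii.] For all $\zeta$ and $m$, the differentials $dP_j(\zeta)$, $j\ge m$, span the complex cotangent space.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\lambda_1,\lambda_2,\dots$ list the functions $\zeta_1-c$ and $\zeta_2-c$ with $c\in\mathbb Q+i\mathbb Q$, each infinitely often. Put $P_1=\zeta_1$, $a_1=0$, and
\[P_{j+1}=2j\big(P_j^2/c_j-\lambda_j\big).\]
Choose $c_j>0$ so small that $c_j(1+|\lambda_j|)\le1$ on $\ov B_3$, and that $P_{j+1}$ has a zero $a_{j+1}$ with $|a_{j+1}-a_j|<4^{-j}$. The latter is possible by Rouch\'e's theorem, since $P_j$ is nonconstant and $P_j(a_j)=0$.

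Property (i) is immediate, and it implies that $a=\lim a_j$ lies in $K$. Property (iii) holds because $d\lambda_j$ is a combination of $dP_j$ and $dP_{j+1}$. Finally, suppose that $\gamma$ parametrizes an analytic disc in $K$. Then $\lambda\circ\gamma$ has a simple zero for some $\lambda$ in the list. Since $|P_j^2/c_j-\lambda_j|\le1/j$ on $K$, the function $\lambda\circ\gamma$ is a uniform limit of squares of holomorphic functions. This contradicts Hurwitz's theorem.
\end{proof}

Write $z=(z_1,\zeta,z'')\in\C\times\C^2\times\C^{n-3}$ and $v=(\im z_1,\zeta,z'')$. Let
\[Q=[-1,1]\times\ov B_3\times\{|z''|\le1\},\qquad X=\{z:0\le\re z_1\le3,\ v\in Q\}.\]
Fix a smooth function $\psi$ on $\R$ with $\psi=0$ on $(-\infty,1]$ and $\psi',\psi''>0$ on $(1,\infty)$. For small constants $\ep_j>0$, to be chosen below, put
\[\phi_j=\sum_{i=1}^j\ep_i\psi(|P_i|^2),\qquad M_j=\{\re z_1=\phi_j(\zeta)+|z''|^2,\ v\in Q\}.\]

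Fix $b\in C_0^\infty(B_3)$ with $b=1$ on $B_2$. Let $\Theta_j^s(\zeta)$ be the point reached from $\zeta$ in complex time $s\,b(\zeta)$ along the holomorphic vector field
\[X_j=\frac{\partial P_j}{\partial\zeta_2}\frac{\partial}{\partial\zeta_1}-\frac{\partial P_j}{\partial\zeta_1}\frac{\partial}{\partial\zeta_2}.\]
For small $s$ the map $\Theta_j^s$ is a diffeomorphism of $\ov B_3$ that preserves $P_j$. It is holomorphic in $(s,\zeta)$ for $\zeta\in B_2$. For large $\tau_j$ define a diffeomorphism of $X$ by
\[\Phi_j(z)=\big(z_1,\Theta_j^{s_j(z_1)}(\zeta),z''\big),\qquad s_j(z_1)=\frac{e^{-\tau_jz_1}}{\tau_j^k\log\tau_j}.\]
Define $\widetilde\Phi_j$ in the same way, with $s_j(z_1)$ replaced by $\kappa_j(\re z_1)s_j(z_1)$. Here $\kappa_j:\R\to[0,1]$ is smooth, vanishes near $0$, and equals $1$ on $[\ep_j\psi(4),\infty)$. As $\tau_j\to\infty$ with $\ep_j$ fixed,
\begin{equation}\label{Small}
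\Phi_j^{\pm1}\to\id\text{ in }C^k(X)\quad\text{and}\quad\widetilde\Phi_j\to\id\text{ in }C^\infty(X).
\end{equation}
Although $\Phi_j$ has large derivatives of order $k+1$, the next lemma shows that it moves $M_j$ very little in the $C^\infty$ topology.

\begin{lemma}\label{SameImage}
$\Phi_j(M_j)=\widetilde\Phi_j(M_j)$.
\end{lemma}

\begin{proof}
Both maps preserve $z_1$ and $z''$, so we fix these variables. If $\re z_1\ge\ep_j\psi(4)$, the two maps agree. Suppose that $\re z_1<\ep_j\psi(4)$. Each of the equations
\[\phi_j(\zeta)=\re z_1-|z''|^2,\qquad\ep_j\psi(|P_j(\zeta)|^2)=\re z_1-|z''|^2\]
forces $|P_j(\zeta)|<2$, and then they are equivalent by Lemma \ref{Wermer}(i). Hence the slice of $M_j$ is a union of level sets of $P_j$, and both maps preserve it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Irregular}]
Let $F_0=\id$, $\tau_0=1$ and $F_j=F_{j-1}\circ\Phi_j$. Let $\gamma_j(y)=F_j(iy,a,0)$, and let $\Delta_j$ denote the forward difference of order $k+1$ with step $\pi/\tau_j$ at $y=0$. We choose $\ep_j$ and then $\tau_j\ge2\tau_{j-1}$, inductively, so that
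\begin{itemize}
\item[(a)] $\|\phi_j-\phi_{j-1}\|_{C^j(\ov B_3)}\le2^{-j}$;
\item[(b)] $F_j(M_j)$ is the graph $\re z_1=g_j(v)$ of a smooth function on $Q$, and $\|g_j-g_{j-1}\|_{C^j(Q)}\le2^{-j}$;
\item[(c)] $|\Phi_j-\id|\le2^{-j-2}$ and $\|F_j^{\pm1}-F_{j-1}^{\pm1}\|_{C^k(X)}\le2^{-j}\tau_{j-1}^{-k-1}$;
\item[(d)] $|\Delta_j\gamma_j|\ge\tau_j^{-k}(\log\tau_j)^{-2}$ if $dP_j(a)\ne0$.
\end{itemize}
Condition (a) holds for small $\ep_j$, and (c) holds for large $\tau_j$ by \eqref{Small}.

For (b), let $\iota_j:Q\to M_j$ be the graph parametrization. By Lemma \ref{SameImage}, $F_j(M_j)$ is parametrized by $F_{j-1}\circ\widetilde\Phi_j\circ\iota_j$. If $\ep_j$ is small and then $\tau_j$ is large, this map is as close as we wish in $C^\infty$ to $F_{j-1}\circ\iota_{j-1}$. Its $v$-component preserves $\im z_1$ and $z''$, is the identity near $|\zeta|=3$, and is close to a diffeomorphism of $Q$. It is therefore a diffeomorphism of $Q$, and (b) follows.

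For (d), Taylor's formula gives
\[\gamma_j(y)=\gamma_{j-1}(y)+s_j(iy)V(y)+O(s_j(0)^2),\]
where $V(y)$ is the image of $X_j(a)$ under the differential of $F_{j-1}$ at $(iy,a,0)$. The function $V$ is smooth and independent of $\tau_j$, and $V(0)\ne0$ if $dP_j(a)\ne0$. Since $s_j(im\pi/\tau_j)=(-1)^ms_j(0)$ and $\Delta_j\gamma_{j-1}=O(\tau_j^{-k-1})$, we get
\[|\Delta_j\gamma_j|=\big(2^{k+1}|V(0)|+o(1)\big)s_j(0)\quad\text{as }\tau_j\to\infty.\]
This gives (d) and completes the induction.

Let $\phi$, $g$ and $F$ be the limits of $\phi_j$, $g_j$ and $F_j$. The functions $\phi$ and $g$ are smooth. The map $F$ is a homeomorphism of $X$, and $F^{\pm1}$ are of class $C^k$. By (c), they are holomorphic at the interior points of $X$ where $|\zeta|<1$. Moreover, $F$ maps the graph of $\phi+|z''|^2$ onto the graph of $g$, and the region above the first onto the region above the second.

Let $M$ be a small neighborhood of $(0,a,0)$ in the first graph, and put $M'=F(M)$ and $f=F|_M$. The maps $f^{\pm1}$ are uniform limits of the holomorphic maps $F^{\pm1}(z_1+s,\zeta,z'')$ as $s\searrow0$. Hence $f$ is a CR homeomorphism.

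The function $\phi$ is plurisubharmonic and vanishes exactly on $K$. If $\zeta\notin K$, then $|P_j(\zeta)|>2$ for all large $j$, so $\phi$ is strictly plurisubharmonic at $\zeta$ by Lemma \ref{Wermer}(iii). Thus $M$ is pseudoconvex, its Levi form has at most two zero eigenvalues, and it is strictly pseudoconvex on the dense open set where $\zeta\notin K$. On this set $\re z_1>0$, so $F$ is biholomorphic near each of its points. It follows that $M'$ is strictly pseudoconvex on a dense open set, and by continuity it is pseudoconvex.

Along any holomorphic map of the unit disc into $M$, the function $\phi+|z''|^2$ is harmonic. Hence $z''$ is constant, and $\zeta$ is locally constant wherever $\zeta\notin K$. Lemma \ref{Wermer}(ii) now shows that $\zeta$, and therefore $z_1$, is constant. So $M$ contains no analytic disc. Neither does $M'$, since $f^{-1}$ would map such a disc to one in $M$.

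Finally, let $\gamma(y)=f(iy,a,0)$. By (c), $|\gamma-\gamma_j|\le\tau_j^{-k-1}$. By (d) and Lemma \ref{Wermer}(iii),
\[|\Delta_j\gamma|\ge\tfrac12\tau_j^{-k}(\log\tau_j)^{-2}\]
for infinitely many $j$. For a function of class $C^{k+\ep}$ with $0<\ep<1$, the left side would be $O(\tau_j^{-k-\ep})$. Therefore $f$ is not of class $C^{k+\ep}$ near $(0,a,0)$ for any $\ep>0$.
\end{proof}

\begin{thebibliography}{BC88}

\bibitem[BER]{BER} M. S. Baouendi, P. Ebenfelt, and L. P. Rothschild, \emph{Real submanifolds in complex space and their mappings}, Princeton University Press, 1999.

\bibitem[BT]{BT} M. S. Baouendi and F. Treves, \emph{A property of the functions and distributions annihilated by a locally integrable system of complex vector fields}, Ann. of Math. \textbf{113} (1981), 387--421.

\bibitem[Ba86]{Ba86} D. E. Barrett, \emph{Regularity of the Bergman projection and local geometry of domains}, Duke Math. J. \textbf{53} (1986), 333--343.

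\bibitem[Ba92]{Ba92} D. E. Barrett, \emph{Behavior of the Bergman projection on the Diederich-Forn\ae ss worm}, Acta Math. \textbf{168} (1992), 1--10.

\bibitem[B\c{S}]{BS} D. E. Barrett and S. \c{S}ahuto\u{g}lu, \emph{Irregularity of the Bergman projection on worm domains in $\C^n$}, Michigan Math. J. \textbf{61} (2012), 187--198.

\bibitem[Be81]{Be81} S. Bell, \emph{Biholomorphic mappings and the $\ov\partial$-problem}, Ann. of Math. \textbf{114} (1981), 103--113.

\bibitem[Be88]{Be88} S. Bell, \emph{Local regularity of CR homeomorphisms}, Duke Math. J. \textbf{57} (1988), 295--300.

\bibitem[BC82]{BC82} S. Bell and D. Catlin, \emph{Boundary regularity of proper holomorphic mappings}, Duke Math. J. \textbf{49} (1982), 385--396.

\bibitem[BC88]{BC88} S. Bell and D. Catlin, \emph{Regularity of CR mappings}, Math. Z. \textbf{199} (1988), 357--368.

\bibitem[BL]{BL} S. Bell and E. Ligocka, \emph{A simplification and extension of Fefferman's theorem on biholomorphic mappings}, Invent. Math. \textbf{57} (1980), 283--289.

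\bibitem[Bo]{Bo} J.-M. Bony, \emph{Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es}, Ann. Inst. Fourier \textbf{19} (1969), 277--304.

\bibitem[Ch]{Ch} M. Christ, \emph{Global $C^\infty$ irregularity of the $\ov\partial$-Neumann problem for worm domains}, J. Amer. Math. Soc. \textbf{9} (1996), 1171--1185.

\bibitem[DF]{DF} K. Diederich and J. E. Forn\ae ss, \emph{Boundary regularity of proper holomorphic mappings}, Invent. Math. \textbf{67} (1982), 363--384.

\bibitem[DP]{DP} K. Diederich and S. Pinchuk, \emph{Regularity of continuous CR maps in arbitrary dimension}, Michigan Math. J. \textbf{51} (2003), 111--140.

\bibitem[Du]{Du} R. Dujardin, \emph{Wermer examples and currents}, Geom. Funct. Anal. \textbf{20} (2010), 398--415.

\bibitem[Fe]{Fe} C. Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. \textbf{26} (1974), 1--65.

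\bibitem[Fr]{Fr} M. Freeman, \emph{Local complex foliation of real submanifolds}, Math. Ann. \textbf{209} (1974), 1--30.

\bibitem[Ha]{Ha} P. S. Harrington, \emph{The order of plurisubharmonicity on pseudoconvex domains with Lipschitz boundaries}, Math. Res. Lett. \textbf{15} (2008), 485--490.

\bibitem[Hu]{Hu} X. Huang, \emph{Schwarz reflection principle in complex spaces of dimension two}, Comm. Partial Differential Equations \textbf{21} (1996), 1781--1828.

\bibitem[KR]{KR} N. Kerzman and J.-P. Rosay, \emph{Fonctions plurisousharmoniques d'exhaustion born\'ees et domaines taut}, Math. Ann. \textbf{257} (1981), 171--184.

\bibitem[Ko]{Ko} J. J. Kohn, \emph{Global regularity for $\ov\partial$ on weakly pseudo-convex manifolds}, Trans. Amer. Math. Soc. \textbf{181} (1973), 273--292.

\bibitem[KL]{KL} I. Kossovskiy and B. Lamel, \emph{On the analyticity of CR-diffeomorphisms}, arXiv:1408.6711.

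\bibitem[PT]{PT} S. I. Pinchuk and Sh. I. Tsyganov, \emph{The smoothness of CR-mappings between strictly pseudoconvex hypersurfaces}, Math. USSR-Izv. \textbf{35} (1990), 457--467.

\bibitem[\c{S}S]{SS} S. \c{S}ahuto\u{g}lu and E. J. Straube, \emph{Analytic discs, plurisubharmonic hulls, and non-compactness of the $\ov\partial$-Neumann operator}, Math. Ann. \textbf{334} (2006), 809--820.

\bibitem[Sl]{Sl} Z. S\l odkowski, \emph{Local maximum property and $q$-plurisubharmonic functions in uniform algebras}, J. Math. Anal. Appl. \textbf{115} (1986), 105--130.

\bibitem[Su]{Su} H. J. Sussmann, \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. \textbf{180} (1973), 171--188.

\bibitem[Tr]{Tr} J.-M. Tr\'epreau, \emph{Sur le prolongement holomorphe des fonctions CR d\'efinies sur une hypersurface r\'eelle de classe $C^2$ dans $\C^n$}, Invent. Math. \textbf{83} (1986), 583--592.

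\bibitem[We]{We} J. Wermer, \emph{Polynomially convex hulls and analyticity}, Ark. Mat. \textbf{20} (1982), 129--135.

\end{thebibliography}

\end{document}
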